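\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\Comp}{\operatorname{x}}
\newcommand{\Spinc}{\operatorname{Spin}^c}
\newcommand{\HMto}{\check{\mathit{HM}}}
\newcommand{\HMfrom}{\widehat{\mathit{HM}}}
\newcommand{\HMbar}{\overline{\mathit{HM}}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\CSD}{\mathcal{L}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
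\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Minimal genus in 4-manifolds with amenable covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The estimate $\chi_-(\Sigma) \geq |\Sigma \cdot \Sigma|$ is proven for embedded surfaces in every closed smooth 4-manifold that has an amenable cover with vanishing second rational homology. Nothing is assumed about the Seiberg-Witten invariants. In particular, the estimate holds in every smooth 4-manifold that is homotopy equivalent to a circle bundle over an aspherical 3-manifold, or to a mapping torus of one.

The proof rests on an analogue of the Cheeger-Gromov inequality in Floer theory. It shows that the correction terms of a rational homology 3-sphere, and the order of the $U$-torsion in its Floer homology, are bounded linearly by the number of tetrahedra in any triangulation.
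\end{abstract}
\maketitle

\section{Introduction}
How complicated must an embedded surface be in order to represent a given homology class? Following Thurston \cite{Thu86}, we measure a closed surface $\Sigma$ by the number $\chi_-(\Sigma)$, the sum of $-\chi$ over those components which are not spheres. For a closed smooth $4$-manifold $W$ and a class $\sigma \in H_2(W;\IZ)$, let $\Comp(\sigma)$ be the least value of $\chi_-$ on the embedded surfaces representing $\sigma$.

In dimension three this function is the Thurston norm $\|.\|_T$. It is linear on rays, and it depends only on the homotopy type \cite{Gab83}. In dimension four, resolving the intersections of $n$ push-offs of a surface gives
\begin{align*}
\Comp(n\sigma) \leq n^2 |\sigma \cdot \sigma| + O(n),
\end{align*}
and the first question is whether the leading term is correct. Signatures of branched covers \cite{Rok71} account for only half of it. The adjunction inequality gives the full term, but it requires either $b_2^+ = 1$ \cite{KM94, Str03} or a non-vanishing invariant of the smooth structure. See \cite{DL23} for a survey.

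For circle bundles $p \colon W \rightarrow N$ over most irreducible $3$-manifolds, the work of Kronheimer \cite{Kro99}, Friedl-Vidussi \cite{FV14} and Nagel \cite[Theorem 5.6]{Nag16} gives
\begin{align}\label{Eq:Known}
\Comp(\sigma) \geq |\sigma \cdot \sigma| + \|p_*\sigma\|_T.
\end{align}
These proofs use the smooth circle action to find solutions of the Seiberg-Witten equations, so they do not apply to other smooth manifolds of the same homotopy type. We show that the quadratic term is forced by the homotopy type alone. The following is a special case of Theorem~\ref{Thm:Amenable}.

\begin{thm*}
Let $W$ be a closed oriented smooth $4$-manifold. Suppose that $W$ has a regular cover $\widehat W$ with amenable deck group and $H_2(\widehat W;\IQ) = 0$. Then every class $\sigma \in H_2(W;\IZ)$ satisfies
\begin{align*}
\Comp(\sigma) \geq |\sigma \cdot \sigma|.
\end{align*}
Consequently $\Comp(n\sigma) = n^2|\sigma\cdot\sigma| + O(n)$.
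\end{thm*}

In Theorem~\ref{Thm:Examples} we verify the hypothesis for every manifold homotopy equivalent to a circle bundle over an aspherical $3$-manifold, or to a mapping torus of one. It also holds for all aspherical manifolds with amenable fundamental group. For homotopy $4$-tori the estimate already follows from the work of Ruberman and Strle \cite{RS00}, who showed that a Seiberg-Witten invariant of such a manifold is odd.

The estimate is an equality for all classes of the standard $4$-torus. It fails there for locally flat surfaces, by Rudolph's local construction \cite{Rud84}. We do not recover the second summand of \eqref{Eq:Known} for arbitrary smooth structures, see Remark~\ref{Rem:Limits}.

Instead of computing an invariant of $W$, we cut a large compact piece out of $\widehat W$ and apply a Fr{\o}yshov inequality \cite{Fro96} to it. This follows the proofs of the Thom conjecture by Strle \cite{Str03} and Ozsv\'ath-Szab\'o \cite{OS03}, with twisted coefficients as in Behrens-Golla \cite{BG18}. The inequality contains a correction term of the boundary of the piece. This boundary is an unknown $3$-manifold, but by amenability it can be made small compared with the piece. We therefore need to bound the correction terms of a $3$-manifold linearly by its size. Such a bound is given in Theorem~\ref{Thm:Vanishing}. For rational homology spheres it leads to the following in Theorem~\ref{Thm:Linear}.

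\begin{thm*}
There is a natural number $C$ with the following property. If a rational homology $3$-sphere $Y$ has a triangulation with $n$ tetrahedra, then every $\Spinc$-structure $\fs$ on $Y$ satisfies
\begin{align*}
|d(Y,\fs)| \leq Cn \qquad \text{and} \qquad U^{Cn}\cdot \HF_{\mathrm{red}}(Y,\fs) = 0.
\end{align*}
\end{thm*}

Connected sums of the Poincar\'e sphere show that the linear rate is optimal. The theorem is a counterpart in Floer theory of the bounds on $\rho$-invariants due to Cheeger-Gromov \cite{CG85} and Cha \cite{Cha16}. For hyperbolic manifolds, bounds on correction terms were obtained by Lin-Lipnowski \cite{LL25} and Lin \cite{Lin25}. Besides the volume and the injectivity radius, these depend on the spectral gap on coexact $1$-forms. Afton, Kuzbary and Lidman \cite{AKL23} bounded the correction term of an integral homology sphere by word length in the Torelli group.

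The spectral gap is needed if one wants to bound the gradings of all monopoles, because these gradings contain the Chern-Simons functional. We leave that term unestimated. Up to an error linear in the volume, the grading of a monopole is a \emph{negative} multiple of its action. Comparisons of this kind are familiar from \cite{KM07} and from Taubes' work \cite{Tau07}. Since the action decreases along trajectories, a monopole of very high grading cannot flow to a reducible solution, and so it does not affect the correction terms.

\subsection{Conventions}
Manifolds and embeddings are smooth, and manifolds are oriented unless stated otherwise. Floer homology has coefficients in the field $\IF$ with two elements, or in a local system of $\IF$-vector spaces. A $\Spinc$-structure is called torsion if its first Chern class is torsion.

\section{Three-manifolds of bounded geometry}
\subsection{Surgeries and triangulations}
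In this section we construct the metrics for which we will later study the Seiberg-Witten equations.

\begin{defn}
Fix positive numbers $r, c_0, c_1, \ldots$. A closed Riemannian manifold has \emph{bounded geometry} if its injectivity radius is at least $r$ and its curvature tensor satisfies $|\nabla^k R| \leq c_k$ for all $k$. A framed knot in it has \emph{bounded geometry} if it has an embedded tubular neighbourhood of radius $r$, and the $k$-th covariant derivatives of its unit tangent vector and its unit framing vector are bounded by $c_k$.
\end{defn}

An estimate is \emph{uniform} if it depends only on these numbers. The letter $C$ denotes a uniform constant, which may change from line to line. When we construct one metric of bounded geometry from another, the new bounds are understood to depend only on the old ones. The volume is uniformly bounded from below, so additive constants can be absorbed into a term $C \vol(Y)$.

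Bounded geometry amounts to having charts of a fixed size around all points, in which the metric, its inverse and the transition maps are bounded with all derivatives. It is therefore preserved when we use a cut-off function to interpolate between two metrics that are bounded in the same charts. In particular, it is preserved by connected sums along disjoint balls of a fixed radius.

A disc of circumference $\ell$ in the hyperbolic plane has area less than $\ell$. Attach to it a collar of fixed width, on which the warping function is interpolated to the constant $\ell/2\pi$. We obtain a disc $D_\ell$ which is a product near its boundary and has boundary length $\ell$. As long as $\ell$ is bounded away from zero, these discs have uniformly bounded geometry and area at most $C\ell$.

\begin{lem}\label{Lem:Surgery}
Let $Y$ be a closed $3$-manifold and $J \subset Y$ a framed knot, both of bounded geometry. The result of surgery on $J$ has a metric of bounded geometry and volume at most $C \vol(Y)$.
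\end{lem}
\begin{proof}
The length $\ell$ of $J$ is uniformly bounded from below, and the tubular neighbourhood shows that $\ell \leq C\vol(Y)$. The framing gives coordinates on this neighbourhood in which the metric is uniformly bounded. Remove the inner half of the neighbourhood. By interpolation, arrange that the metric near the new boundary is the product of an interval, a longitude of length $\ell$ and a meridian of length one. Then glue in $D_\ell \times S^1$.
\end{proof}

The next proposition does not assume a bound on the valences of the triangulation. It is used only to state our results in terms of tetrahedra.

\begin{prop}\label{Prop:Triangulation}
There are universal bounds such that every closed $3$-manifold $Y$ triangulated with $n$ tetrahedra has a metric of bounded geometry and volume at most $Cn$.
\end{prop}
\begin{proof}
Consider the handle decomposition dual to the triangulation. The union of the $0$- and $1$-handles consists of $n$ copies of one block, glued along discs. We fix a metric on this block which is invariant under the symmetries of the tetrahedron and is a product near the discs. The $2$-handle dual to an edge of valence $v$ is attached along an annulus which runs through $v$ blocks. We may choose the metric on the block such that a neighbourhood of this annulus is the product of a square and a circle of length $v$. Attach $D_v \times [0,1]$, and round the corners invariantly along the circle.

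The valences add up to $6n$. So we obtain a metric of bounded geometry and volume at most $Cn$ on the complement of the $3$-handles, and we may take it to be a product on a collar of width one. The boundary consists of spheres of total area at most $Cn$. It remains to fill a sphere $(S,h)$ of bounded geometry by a ball of bounded geometry and volume at most $C\area(S)$.

Choose three points of $S$ whose mutual distances are uniformly bounded from below. Identify $S$ conformally with the unit sphere $(S^2,h_0)$ in $\IR^3$, sending them to three points fixed in advance, and write $h = \rho^{-2}h_0$. Every point of $S$ is the centre of an isothermal chart, defined on the unit disc, which misses two of the three points and in which $h = e^{2u}|dz|^2$ with $u$ and its derivatives uniformly bounded. After one of finitely many M\"obius transformations, this chart becomes a univalent function $f$ with values in $\IC \setminus \{0\}$ and $|f(0)| \leq 1$. By Koebe's theorems we have $|f'(0)| \leq 4$, and on $\{|z| \leq 1/2\}$ the functions $f$ and $\log (f'/f'(0))$ are bounded with all derivatives. It follows that
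\begin{align*}
|\nabla^k \rho|_{h_0} \leq C_k\, \rho^{1-k} \quad \text{for } k \geq 1, \qquad \rho \leq C.
\end{align*}
In particular $\rho$ is uniformly Lipschitz on the round sphere.

Let $\delta(x)$ be the regularised distance \cite[Section VI.2]{Ste70} from $(x,0) \in \IR^3 \times \IR$ to the graph $\{(y,\rho(y)) : y \in S^2\}$. It is smooth, it is comparable to the distance, and it satisfies $|\partial^k \delta| \leq C_k \delta^{1-k}$. Thus the metric $\delta^{-2}|dx|^2$ has bounded geometry. Because $\rho$ is Lipschitz, the value of $\delta$ at $(1-t)y$ is comparable to $\rho(y) + t$ for $y \in S^2$ and $0 \leq t \leq 1$. So the unit ball has volume at most
\begin{align*}
C\int_{S^2} \int_0^1 (\rho + t)^{-3} \, dt \, d\!\area_{h_0} \leq C \int_{S^2} \rho^{-2} \, d\!\area_{h_0} = C \area(S).
\end{align*}
For a small uniform $\varepsilon > 0$, the collar $(y,t) \mapsto (1 - \varepsilon t \rho(y))y$ pulls this metric back to a metric on $S \times [0,1]$ which is uniformly equivalent to $h + dt^2$ and has bounded derivatives. We interpolate to $h+dt^2$ and glue in the ball.
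\end{proof}

\subsection{Eta invariants}
The following estimate goes back to \cite{CG85} and \cite{Ram93}. We recall its proof, since it matters that no spectral gap is involved.

\begin{prop}[Cheeger-Gromov, Ramachandran]\label{Prop:Eta}
Let $Y$ be a closed $3$-manifold of bounded geometry. Let $D$ be the odd signature operator, or the Dirac operator of a $\Spinc$-connection whose curvature is uniformly bounded with all covariant derivatives.
\begin{enumerate}
\item The number of eigenvalues of $D$ in $[-\Lambda,\Lambda]$ is at most $C e^{\Lambda^2} \vol(Y)$.
\item We have $|\eta(D)| \leq C\vol(Y)$.
\end{enumerate}
\end{prop}
\begin{proof}
In suitable local trivialisations the coefficients of $D$ are uniformly bounded with all derivatives. So for $t \leq 1$ the heat kernel has an asymptotic expansion with uniform remainders. This gives $\Tr e^{-D^2} \leq C\vol(Y)$, and (1) follows. For (2) we use
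\begin{align*}
\eta(D) = \frac{1}{\sqrt \pi} \int_0^\infty t^{-1/2} \Tr \big(D e^{-tD^2}\big)\, dt.
\end{align*}
By \cite[Theorem 2.4]{BF86} the pointwise trace of $De^{-tD^2}$ is $O(t^{1/2})$. Hence the integral over $[0,1]$ is bounded by $C\vol(Y)$. An eigenvalue $\lambda$ contributes at most $e^{-\lambda^2}$ in absolute value to the part over $[1,\infty)$, which is therefore bounded by $\Tr e^{-D^2}$.
\end{proof}

Note that (1) implies $b_1(Y) \leq C\vol(Y)$.

\section{Monopole Floer homology}
\subsection{The chain complexes}
We recall what we need from \cite{KM07}. Let $Y$ be a closed connected Riemannian $3$-manifold with a torsion $\Spinc$-structure $\fs$. For a $\Spinc$-connection $B$, denote by $B^t$ the induced connection on the determinant line bundle. Fix $B_0$ such that $B_0^t$ is flat, and write $b = B^t - B_0^t$. The Chern-Simons-Dirac functional
\begin{align*}
\CSD(B,\Psi) = -\frac18 \int_Y b \wedge db + \frac12 \int_Y \langle D_B\Psi, \Psi\rangle
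\end{align*}
is invariant under the full gauge group. Its reducible critical points form a torus $\IT(Y)$ of dimension $b_1(Y)$, on which $\CSD$ vanishes.

One adds to $\CSD$ a function $\mathfrak f$ whose gradient is an admissible perturbation. Such perturbations are dense in a suitable Banach space \cite[Sections 11.6, 15.1 and 22.1]{KM07}. We normalise $\mathfrak f(B_0,0) = 0$ and call
\begin{align*}
\Act := \frac{1}{2\pi^2}(\CSD + \mathfrak f)
\end{align*}
the \emph{action}. The critical points in the blown-up configuration space will be called \emph{generators}. Over each reducible critical point lies one generator for every eigenvalue of the perturbed Dirac operator. It is boundary-stable if the eigenvalue is positive, and boundary-unstable otherwise. The irreducible, boundary-stable and boundary-unstable generators span vector spaces $C^o$, $C^s$ and $C^u$. The three Floer complexes are
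\begin{align*}
\check C = C^o \oplus C^s, \qquad \hat C = C^o \oplus C^u, \qquad \bar C = C^s \oplus C^u.
\end{align*}
Their homology groups form an exact sequence
\begin{align*}
\ldots \rightarrow \HMto_j(Y,\fs) \rightarrow \HMfrom_j(Y,\fs) \overset{p_*}{\rightarrow} \HMbar_{j-1}(Y,\fs) \overset{i_*}{\rightarrow} \HMto_{j-1}(Y,\fs) \rightarrow \ldots
\end{align*}
of modules over $\IF[U] \otimes \Lambda^*(H_1(Y;\IZ)/\text{torsion})$, and the chain map $i$ is the identity on $C^s$. The differentials, the chain maps $i$ and $p$, and the chain maps inducing the module structure all count trajectories of the downward gradient flow, possibly broken or constant \cite[Sections 22 and 25.3]{KM07}. Therefore \emph{none of them increases the action}. This remains true with local coefficients.

We use the rational grading
\begin{align}\label{Eq:Grading}
\gr(\fa) = -\gr_z(\fa_0, X, \fa) + \tfrac14 \big(c_1(\ft)^2 - 2\chi(X) - 3\sign(X)\big).
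\end{align}
Here $(X,\ft)$ is any $\Spinc$-cobordism from $S^3$ to $Y$, the generator $\fa_0$ is the lowest boundary-stable one of $S^3$, and $\gr_z$ is the formal dimension of the moduli space. This differs by $b_1(Y)/2$ from the grading in \cite[Section 28.3]{KM07}. With our normalisation, the degree of any cobordism map is given by the second summand of \eqref{Eq:Grading}. In $\bar C$ the grading of boundary-unstable generators is lowered by one. The generators over a reducible critical point then occupy every second degree, in the order of their eigenvalues.

The exact sequence above is isomorphic, as a sequence of modules, to the one relating $\HF^+$, $\HF^-$ and $\HF^\infty$ \cite{KLT20}. The absolute gradings of $\HMto$ and $\HF^+$ agree \cite{Tau10, CGH24, Cri13, HR17, Ram18}. In particular, $\HF_{\mathrm{red}}(Y,\fs)$ is the cokernel of $i_*$. For a rational homology sphere, the correction term $d(Y,\fs)$ is the least degree in which $i_*$ is non-zero.

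\subsection{Grading and action}
The next proposition is the main estimate of the article.

\begin{prop}\label{Prop:Action}
Suppose that $Y$ has bounded geometry. There is a number $0 \leq \kappa \leq C\vol(Y)$ such that the following holds for every sufficiently small admissible perturbation.
\begin{enumerate}
\item Every irreducible generator $\fa$ satisfies $|\gr(\fa) + \Act(\fa)| \leq \kappa$.
\item Every reducible generator $\fa$ satisfies $|\Act(\fa)| \leq 1$. Moreover, $\gr(\fa) \geq -\kappa$ if it is boundary-stable, and $\gr(\fa) \leq \kappa$ if it is boundary-unstable.
\end{enumerate}
\end{prop}
\begin{proof}
We write $O(V)$ for a quantity bounded in absolute value by $C\vol(Y)$.

First let $(B,\Psi)$ be a critical point of the unperturbed functional. The Weitzenb\"ock formula and the maximum principle bound $|\Psi|$ pointwise in terms of the scalar curvature. The curvature of $B^t$ is a quadratic expression in $\Psi$, so it is bounded too. Elliptic bootstrapping in Coulomb gauge on balls of a fixed radius now gives uniform bounds on all covariant derivatives of $\Psi$ and of the curvature. Thus Proposition~\ref{Prop:Eta} applies to $D_B$.

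Choose a compact $\Spinc$-manifold $(X,\ft)$ with boundary $(Y,\fs)$. Extend the metric and the connection $B$ to a metric and a connection $A$ on $X$ which are translation invariant on a collar. Denote by $I(B,\Psi)$ the real index of the linearised and gauge-fixed Seiberg-Witten operator at a configuration extending $(B,\Psi)$, with spectral boundary conditions. Its tangential operator is the extended Hessian $H_{B,\Psi}$.

The operator $H_{B,0}$ is the direct sum of $D_B$ and the odd signature operator. The difference $H_{B,\Psi} - H_{B,0}$ has order zero and is linear in $\Psi$, so its norm has a uniform bound $\Lambda$. Along the path $H_{B,s\Psi}$, $0 \leq s \leq 1$, only the eigenvalues which start in $[-\Lambda,\Lambda]$ can reach zero. By Proposition~\ref{Prop:Eta}~(1) we get
\begin{align}\label{Eq:Kernel}
I(B,\Psi) - I(B,0) = O(V), \qquad \dim \ker H_{B,\Psi} = O(V).
\end{align}

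At $(B,0)$ the operator on $X$ is the sum of $D_A^+$ and $d^* \oplus d^+$. We apply the index theorem of Atiyah, Patodi and Singer \cite{APS75} to both, and eliminate the Pontryagin form by their signature formula. The boundary contributions are eta invariants and dimensions of kernels, which are $O(V)$ by Proposition~\ref{Prop:Eta}. Hence
\begin{align*}
I(B,0) = \frac14\Big( -\frac{1}{4\pi^2}\int_X F_{A^t} \wedge F_{A^t} - 2\chi(X) - 3\sign(X) \Big) + O(V).
\end{align*}
Compare $A$ with a connection extending $B_0$. By Stokes' theorem and $D_B\Psi = 0$ we have
\begin{align*}
-\frac{1}{4\pi^2}\int_X F_{A^t} \wedge F_{A^t} = c_1(\ft)^2 - \frac{1}{4\pi^2}\int_Y b \wedge db = c_1(\ft)^2 + \frac{2}{\pi^2}\CSD(B,\Psi).
\end{align*}
Together these equations give
\begin{align}\label{Eq:Index}
-I(B,\Psi) + \tfrac14\big(c_1(\ft)^2 - 2\chi(X) - 3\sign(X)\big) = -\frac{1}{2\pi^2}\CSD(B,\Psi) + O(V).
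\end{align}

Now take a sequence of admissible perturbations tending to zero, and a critical point $\alpha_n$ of each perturbed functional. After gauge transformations and passing to a subsequence, the $\alpha_n$ converge to an unperturbed critical point $(B,\Psi)$, see \cite[Section 11.6]{KM07}. The actions converge to $\CSD(B,\Psi)/2\pi^2$, and the perturbed extended Hessians converge to $H_{B,\Psi}$. So for large $n$ the index associated with $\alpha_n$ differs from $I(B,\Psi)$ by at most $\dim\ker H_{B,\Psi}$.

If $\alpha_n$ is irreducible, let $\fa_n$ be the corresponding generator. If it is reducible, let $\fa_n$ be the lowest boundary-stable generator over it. In both cases the index just considered agrees, up to a universal constant, with the formal dimension in \eqref{Eq:Grading} for the complement of a ball in $X$. By \eqref{Eq:Kernel} and \eqref{Eq:Index} we obtain $\gr(\fa_n) + \Act(\fa_n) = O(V)$ for large $n$. The constant does not depend on the sequence. So the estimate holds for all critical points of all sufficiently small perturbations, which proves (1).

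Reducible critical points converge to points of $\IT(Y)$, so their actions tend to zero. Thus the lowest boundary-stable generator over each of them has grading $O(V)$. As the generators over it are ordered by their eigenvalues, this proves (2).
\end{proof}

\subsection{Correction terms}
We now combine this estimate with the monotonicity of the action.

\begin{thm}\label{Thm:Vanishing}
Let $Y$ be a closed connected $3$-manifold of bounded geometry with a torsion $\Spinc$-structure $\fs$, and let $\Gamma$ be a local system.
\begin{enumerate}
\item The map $p_*$ vanishes on $\HMfrom_j(Y,\fs;\Gamma)$ for $j > C\vol(Y)$.
\item The map $i_*$ vanishes on $\HMbar_j(Y,\fs;\Gamma)$ for $j < -C\vol(Y)$.
\end{enumerate}
\end{thm}
\begin{proof}
Choose a perturbation as in Proposition~\ref{Prop:Action}. For $j > \kappa + 1$, all generators of $\hat C_j$ are irreducible and have action less than $-1$. The generators of $\bar C$ have action at least $-1$. So $p$ vanishes on $\hat C_j$.

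For $j < -\kappa - 1$, all generators of $\check C_j$ are irreducible and have action greater than $1$. The generators of $\bar C$ have action at most $1$. So $i$ vanishes on $\bar C_j$.
\end{proof}

\begin{thm}\label{Thm:Linear}
There is a natural number $C$ such that
\begin{align*}
|d(Y,\fs)| \leq Cn \qquad \text{and} \qquad U^{Cn}\cdot \HF_{\mathrm{red}}(Y,\fs) = 0
\end{align*}
for every rational homology $3$-sphere $Y$ triangulated with $n$ tetrahedra and every $\Spinc$-structure $\fs$ on $Y$.
\end{thm}
\begin{proof}
Equip $Y$ with the metric of Proposition~\ref{Prop:Triangulation}. The map $i_*$ is non-zero in degree $d = d(Y,\fs)$. It vanishes on the non-zero group $\HMbar_{d-2}(Y,\fs)$, so $p_*$ is non-zero on $\HMfrom_{d-1}(Y,\fs)$. The first claim follows from Theorem~\ref{Thm:Vanishing}.

For the second claim, choose a perturbation as in Proposition~\ref{Prop:Action}, and let $k$ be the least integer greater than $\kappa$. If $\fa$ and $\fb$ are irreducible generators with $\gr(\fb) = \gr(\fa) - 2k$, then
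\begin{align*}
\Act(\fb) \geq \Act(\fa) + 2k - 2\kappa > \Act(\fa).
\end{align*}
So the chain map $U^k$ on $\check C$ has no matrix entries between irreducible generators. Let $x \in \check C_j$ be a cycle. We distinguish three cases.
\begin{description}
\item[Low degree] If $j < -\kappa$, then all generators of degree at most $j$ are irreducible. Hence $U^k x = 0$.
\item[Middle degree] If $-\kappa \leq j \leq \kappa + 2$, then $U^{k+1}x$ has low degree. Hence $U^{2k+1}x = 0$.
\item[High degree] If $j > \kappa + 2$, write $x = x^o + x^s$. In the degrees $j$ and $j-1$ we have $\bar C = C^s$. As $i$ is a chain map, the boundary of $x^s$ lies in $C^s$. The generators in $x^o$ have action less than $-1$, so the boundary of $x^o$ lies in $C^o$. Thus both summands are cycles, and $[x^s]$ is in the image of $i_*$. By the same action bound $U^k x^o$ lies in $C^o$, and so it vanishes.
\end{description}
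Therefore $U^{2k+1}$ annihilates the cokernel of $i_*$.
\end{proof}

\begin{rem}
For a hyperbolic rational homology sphere with injectivity radius at least $\varepsilon \in (0,1]$, we can use the hyperbolic metric rescaled by $1/\varepsilon$ instead. The same proof gives both conclusions with $\varepsilon^{-3}\vol(Y)$, rounded up, in place of $n$.
\end{rem}

\section{Embedded surfaces in 4-manifolds}
We can now state the main theorem in its general form.

\begin{thm}\label{Thm:Amenable}
Let $W$ be a closed connected $4$-manifold and $q \colon \widehat W \rightarrow W$ a regular cover with amenable deck group. Suppose that the intersection form on $H_2(\widehat W;\IZ)$ vanishes. Let $\sigma \in H_2(W;\IZ)$, and let $k \geq 1$ divide $\sigma \cdot q_*u$ for all $u \in H_2(\widehat W;\IZ)$. Then
\begin{align*}
\Comp(\sigma) \geq \Big(1 - \frac2k\Big)\, |\sigma\cdot\sigma|.
\end{align*}
In particular, if all the numbers $\sigma \cdot q_*u$ vanish, then $\Comp(\sigma) \geq |\sigma \cdot \sigma|$.
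\end{thm}

The proof has three steps. First we show that a semidefinite cobordism induces a non-zero map on $\HMbar$. From this and Theorem~\ref{Thm:Vanishing} we derive an adjunction inequality for manifolds with boundary. Finally we apply it to large pieces of $\widehat W$.

\subsection{Semidefinite cobordisms}
Let $X$ be a connected cobordism between connected $3$-manifolds $Y_0$ and $Y_1$, with $b_1(X) = 0$. Let $\ft$ be a $\Spinc$-structure whose restrictions $\fs_0$ and $\fs_1$ to the ends are torsion.

The space of blown-up configurations on $Y_1$ modulo gauge has fundamental group $H^1(Y_1;\IZ)$. Let $\Gamma$ be the local system with fibre $R = \IF[H^1(Y_1;\IZ)]$ given by its universal cover. The corresponding space for $(X,\ft)$ is simply connected, so restriction to $Y_1$ lifts to this cover. A lift defines a morphism over $X$ from the constant system $R$ to $\Gamma$ in the sense of \cite[Section 23.3]{KM07}. Together with the inclusion $\IF \subset R$, it induces maps
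\begin{align*}
\HMfrom(Y_0,\fs_0) \rightarrow \HMfrom(Y_1,\fs_1;\Gamma), \qquad \HMbar(Y_0,\fs_0) \rightarrow \HMbar(Y_1,\fs_1;\Gamma),
\end{align*}
which commute with $p_*$.

\begin{defn}
A homogeneous element $x \in \HMbar(Y_0,\fs_0)$ is a \emph{top class} if $\gamma_1 \cdots \gamma_b \cdot x \neq 0$ for a basis $\gamma_1,\ldots,\gamma_b$ of $H_1(Y_0;\IZ)/\text{torsion}$.
\end{defn}

The next lemma extends the computation in \cite[Section 39.1]{KM07}. See \cite{BG18} for the corresponding use of twisted coefficients in Heegaard Floer homology.

\begin{lem}\label{Lem:Semidefinite}
If $b_2^+(X) = 0$, then every top class has non-zero image in $\HMbar(Y_1,\fs_1;\Gamma)$.
\end{lem}
\begin{proof}
Only reducible solutions are involved. We first describe their underlying connections.

Attach cylindrical ends to $X$. The class $c_1(\ft)$ has an $L^2$ harmonic representative, which is anti-self-dual because $b_2^+(X) = 0$. Let $A_0$ be a connection with the corresponding curvature. Denote by $\Pi$ the map which sends a connection on $Y_i$ to its harmonic part in $\IT(Y_i)$. Along the end $Y_i$, the harmonic part of $A_0$ is a constant $y_i$.

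Choose Morse-Smale functions $f_i$ on $\IT(Y_i)$, each with a single local maximum and a single local minimum. Arrange that $y_0$ is the maximum of $f_0$ and that $y_1$ is the minimum of $f_1$. We perturb the functionals by $f_i \circ \Pi$, as in \cite[Section 35.1]{KM07}. The reducible critical points and trajectories on $Y_i$ are then those of $f_i$. On $X$ the perturbations are multiplied by a cut-off function $\beta(t)$ supported on the ends.

We claim that $A_0$ is the only perturbed anti-self-dual connection on $X$ of finite energy, up to gauge. Let $A$ be another one. On each end define a path $h(t)$ of harmonic $1$-forms by integrating $-\beta(t)\nabla f_i(\Pi A(t))$, starting with zero where the end begins. Regard $h$ as a $1$-form on $X$. The equation for $A$ says that $a = A - A_0 - h$ satisfies $d^+a = 0$. So $da$ is an exact $L^2$ harmonic form, and it vanishes by \cite[Proposition 4.9]{APS75}. As $b_1(X) = 0$, we may assume $a = 0$. Then $h$ solves
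\begin{align*}
\dot h = -\beta(t) \nabla f_i(y_i + h)
\end{align*}
with initial value zero. Hence $h = 0$, which proves the claim.

The same argument shows that the linearised equation has no kernel modulo gauge. It is also surjective. Indeed, since $b_2^+(X) = 0$, every exponentially decaying self-dual form is $d^+$ of a $1$-form with harmonic limits. One corrects this $1$-form by solving the linearised equation for $h$, and the result decays because $y_0$ is a maximum and $y_1$ a minimum.

Now add small generic perturbations, so that all moduli spaces in the blow-up are regular. The spaces of connections above are regular and compact up to breaking. So there is still a single connection on $X$, running from the maximum to the minimum, and the flows on the ends still have the Morse complexes of the $f_i$.

Next we count the solutions in the blow-up over an isolated connection, either on $X$ or, modulo translation, on a cylinder. Fix a generator over its first limit. There is exactly one generator over its second limit for which the reducible moduli space has dimension zero. The solutions are lines in the kernel of a Dirac operator of complex index one, acting on weighted spaces determined by the two eigenvalues. A non-zero element of this kernel has a non-zero leading term at both ends, since it would otherwise lie in a moduli space of negative dimension. The eigenvalues are simple, so the kernel is a single line. Thus every isolated connection contributes exactly one solution.

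Filter the complexes $\bar C$ by the Morse index of $f_i$. Each graded piece is supported in degrees of one parity. The action of $H_1(Y_0;\IZ)$ has odd degree, so it strictly lowers the filtration. It follows that a cycle representing a top class contains a generator over the maximum of $f_0$. By the count above, the cobordism map sends this cycle to a generator over the minimum of $f_1$, with coefficient a group element of $H^1(Y_1;\IZ)$.

By the same count, the first differential in the spectral sequence of $\bar C(Y_1,\fs_1;\Gamma)$ is the Morse differential of $f_1$ with coefficients in $\Gamma$. Its homology is that of the universal cover of $\IT(Y_1)$, repeated in every second degree. This is concentrated in filtration level zero, where it is spanned by the generators over the minimum. So these generators are non-zero in $\HMbar(Y_1,\fs_1;\Gamma)$.
\end{proof}

\subsection{An adjunction inequality with boundary}
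The genus of the surface enters through the following known computation, compare \cite[Section 9]{OS03}.

\begin{lem}[Ozsv\'ath-Szab\'o]\label{Lem:CircleBundle}
Let $\nu$ be the disc bundle with Euler number $m > 0$ over a closed connected surface $\Sigma$ of genus $g$. Let $\ft$ be a $\Spinc$-structure on $\nu$ such that $c = \langle c_1(\ft),[\Sigma]\rangle$ satisfies $|c| + 2g \leq m$. Then the image of $p_*$ in $\HMbar(\partial\nu,\ft|_{\partial\nu})$ contains a top class of degree
\begin{align*}
g - 2 + \frac{c^2 - m}{4m}.
\end{align*}
\end{lem}
\begin{proof}
We work in Heegaard Floer homology. The manifold $\partial \nu$ is the result of $m$-surgery on the Borromean knot of genus $g$ in $\#^{2g} S^1\times S^2$. Up to conjugation, our $\Spinc$-structure has the label $s = (m - |c|)/2$, and $g \leq s \leq m/2$.

As $m \geq 2g-1$, the large surgery formula applies, see \cite[Section 4]{OS04} and \cite{OS08}. It identifies the complex computing $\HF^-$ with the subcomplex $\{i < 0,\, j < s\}$ of the knot complex, with degrees raised by $((m-2s)^2 - m)/4m$. The knot complex has a model in which $j - i \leq g$, so this subcomplex is just $\{i<0\}$. In other words, the $2$-handle cobordism identifies the map $\HF^- \rightarrow \HF^\infty$ of $\partial\nu$ with that of $\#^{2g}S^1\times S^2$, compatibly with the action of first homology. For the latter manifold, the highest element of $\HF^-$ has degree $g-2$ and maps to a top class.
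\end{proof}

For closed manifolds, the next theorem is essentially due to Strle \cite{Str03}. We obtain it for arbitrary boundary, with an error that is linear in the volume of the boundary.

\begin{thm}\label{Thm:Boundary}
Let $Z$ be a compact connected $4$-manifold with $b_2^+(Z) = 1$, whose boundary $Y$ is connected and has a metric of bounded geometry. Let $\Sigma \subset Z$ be a closed connected surface of genus $g$ with $\Sigma \cdot \Sigma > 0$. Let $\ft$ be a $\Spinc$-structure which is torsion on $Y$. If
\begin{align*}
2g \leq \Sigma\cdot\Sigma - |\langle c_1(\ft),[\Sigma]\rangle|,
\end{align*}
then $c_1(\ft)^2 - \sign(Z) \leq C\vol(Y)$.
\end{thm}
\begin{proof}
Write $m = \Sigma\cdot\Sigma$ and $c = \langle c_1(\ft),[\Sigma]\rangle$. The complement of a tubular neighbourhood $\nu$ of $\Sigma$ is a negative semidefinite cobordism from $\partial\nu$ to $Y$. Perform surgery on loops representing a basis of its first rational homology. This does not change the rational intersection form, and the $\Spinc$-structure extends over the result with the same square. We obtain a cobordism $(X,\ft')$ with $b_1(X) = b_2^+(X) = 0$ and
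\begin{align*}
\sign(X) = \sign(Z) - 1, \qquad c_1(\ft')^2 = c_1(\ft)^2 - \frac{c^2}{m}.
\end{align*}

Since $b_1(X) = 0$, we have $b_3(X) = 1$, and the radical of the intersection form has rank $b_2(\partial X) = 2g + b_1(Y)$. Therefore $\chi(X) = -\sign(X) + 2g + b_1(Y)$, and the cobordism map has degree
\begin{align*}
\frac{c_1(\ft')^2 - \sign(X)}{4} - g - \frac{b_1(Y)}{2}.
\end{align*}
Apply this map to the top class of Lemma~\ref{Lem:CircleBundle}. The result lies in the image of $p_*$, and it is non-zero by Lemma~\ref{Lem:Semidefinite}. Its degree is
\begin{align*}
\frac{c_1(\ft)^2 - \sign(Z)}{4} - 2 - \frac{b_1(Y)}{2}.
\end{align*}
By Theorem~\ref{Thm:Vanishing} this number is at most $C\vol(Y)$. As $b_1(Y) \leq C\vol(Y)$, the claim follows.
\end{proof}

Before we return to closed manifolds, we note a consequence for the slice genus $g_4$. Related bounds, based on the knot signature, are given in \cite{DJLT24}.

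\begin{cor}\label{Cor:Knots}
There is a universal constant $C$ such that the following holds. If the result of $m$-surgery on a knot $K \subset S^3$ has a triangulation with $n$ tetrahedra, then
\begin{align*}
2g_4(K) \geq |m| - C\sqrt{n|m|}.
\end{align*}
\end{cor}
\begin{proof}
After mirroring we may assume $m > 2g_4(K)$. The trace of the surgery contains a surface of genus $g_4(K)$ and self-intersection $m$. There is a $\Spinc$-structure whose Chern class evaluates on it to $m - 2g_4(K)$. Theorem~\ref{Thm:Boundary} and Proposition~\ref{Prop:Triangulation} give $(m - 2g_4(K))^2/m - 1 \leq Cn$.
\end{proof}

\subsection{F{\o}lner domains}
We now cut pieces out of the cover and close up the surface inside them. The closing is done with a single $2$-handle, in order to keep $b_2^+$ equal to one.

\begin{proof}[Proof of Theorem~\ref{Thm:Amenable}]
The hypotheses do not depend on the orientation of $W$, so we may assume $\sigma\cdot\sigma > 0$. Let $\Sigma$ be an embedded surface representing $\sigma$.

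Suppose a component of $\Sigma$ has compact lifts. As the intersection form of $\widehat W$ vanishes, this component has self-intersection zero and is orthogonal to all classes $q_*u$. Discarding it changes neither $\sigma \cdot \sigma$ nor the hypothesis, and does not increase $\chi_-$. So we may assume that $\widehat\Sigma = q^{-1}(\Sigma)$ has no compact components. Then $\widehat W$ is non-compact and $\Sigma$ has no spherical components, so $\chi_-(\Sigma) = -\chi(\Sigma)$.

Fix a metric on $W$ and a normal vector field $v$ along $\Sigma$ with non-degenerate zeros, and lift both to $\widehat W$. In this proof, constants may depend on these data and on $k$, but not on the set $F$ below.

\medskip\noindent\emph{The domains.}
Denote the deck group by $G$. Choose a compactly supported function $\psi \geq 0$ on $\widehat W$ whose translates $\gamma\psi$ form a partition of unity. Let $P$ be a compact neighbourhood of its support. Let $E$ be the finite set of those $\gamma \in G$ for which the support of $\gamma\psi$ meets $P$. For a finite non-empty set $F \subset G$ define
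\begin{align*}
\psi_F = \sum_{\gamma \in F} \gamma\psi, \qquad \partial F = \{ \gamma \in G : \gamma E \text{ meets both } F \text{ and } G \setminus F\}.
\end{align*}
By amenability the ratio $|\partial F|/|F|$ can be made arbitrarily small.

For $\gamma \notin \partial F$ the function $\psi_F$ is constant on $\gamma P$, with value $1$ if $\gamma \in F$ and value $0$ otherwise. For any $\gamma$, its restriction to $\gamma P$ is a translate of one of the finitely many functions $\psi_{E'}$ with $E' \subset E$. Pick $a \in (0,1)$ which is a regular value of these functions and of their restrictions to $\widehat \Sigma$, and which they do not attain at a zero of $v$. Set
\begin{align*}
Z_0 = \{\psi_F \geq a\}, \qquad S = Z_0 \cap \widehat\Sigma, \qquad L = \partial S.
\end{align*}
The link $L \subset \partial Z_0$ is framed by $v$. There are only finitely many local models for the manifold $\partial Z_0$ and this framed link. So they have bounded geometry, with bounds independent of $F$. Moreover $\vol(\partial Z_0) = O(|\partial F|)$, and hence $\partial Z_0$ and $L$ have $O(|\partial F|)$ components.

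Every point of $W$ has $|F| + O(|\partial F|)$ preimages in $Z_0$. By the Gauss-Bonnet formula, and by counting the zeros of $v$, the Euler characteristic and the relative normal Euler number of $S$ are
\begin{align*}
\chi(S) = |F|\, \chi(\Sigma) + O(|\partial F|), \qquad e(S,v) = |F|\, \sigma\cdot\sigma + O(|\partial F|).
\end{align*}

\medskip\noindent\emph{Closing up the surface.}
Join the components of $L$ in a chain by attaching $1$-handles to $Z_0$. Inside each of them attach an oriented band to $S$, and extend the framing over it. Attach further $1$-handles, again in a chain, to make the boundary connected. We obtain a manifold $Z_1$ and a surface $S_1 \subset Z_1$ whose boundary is a framed knot $J$. Both $Z_1$ and $S_1$ are connected, because every component of $Z_0$ and of $S$ has non-empty boundary.

On the boundary we have only formed connected sums along disjoint balls of a fixed radius. Thus $\partial Z_1$ and $J$ have bounded geometry, and $\vol(\partial Z_1) = O(|\partial F|)$. Insert fewer than $2k$ twists into the framing of $J$, so that the relative Euler number $m$ of $S_1$ becomes divisible by $2k$.

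Attach a $2$-handle along $J$, and call the result $Z$. By Lemma~\ref{Lem:Surgery} its boundary $Y$ has a metric of bounded geometry and volume $O(|\partial F|)$. The core of the handle caps off $S_1$ to a closed connected surface $\Sigma'$ of self-intersection $m$. Denoting its genus by $g$, we have
\begin{align}\label{Eq:Density}
2g = |F|\,\chi_-(\Sigma) + O(|\partial F|), \qquad m = |F|\,\sigma\cdot\sigma + O(|\partial F|).
\end{align}
From now on we take $|\partial F|/|F|$ so small that $m > 0$.

\medskip\noindent\emph{The $\Spinc$-structure.}
We have $H_2(Z;\IZ) = H_2(Z_0;\IZ) \oplus \IZ[\Sigma']$. The intersection form vanishes on the first summand, so $b_2^+(Z) = 1$. Since $m$ is even, the form is even.

The intersection number of $\Sigma'$ with $u \in H_2(Z_0;\IZ)$ is $\sigma \cdot q_*u$. Consequently $u \mapsto \frac2k\, [\Sigma'] \cdot u$ takes even integer values on all of $H_2(Z;\IZ)$. The Chern class of any $\Spinc$-structure does so too. After tensoring with a line bundle that realises half the difference, we find a $\Spinc$-structure $\ft$ whose rational Chern class is Poincar\'e dual to $\frac2k[\Sigma']$. It is torsion on $Y$, and
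\begin{align*}
\langle c_1(\ft),[\Sigma']\rangle = \frac{2m}{k}, \qquad c_1(\ft)^2 - \sign(Z) \geq \frac{4m}{k^2} - 1.
\end{align*}
By \eqref{Eq:Density} the last number exceeds $C\vol(Y)$ once $|\partial F|/|F|$ is small enough. Then Theorem~\ref{Thm:Boundary} implies
\begin{align*}
2g > m - \frac{2m}{k}.
\end{align*}
Divide by $|F|$ and let $|\partial F|/|F|$ tend to zero. With \eqref{Eq:Density} we obtain $\chi_-(\Sigma) \geq (1 - 2/k)\,\sigma\cdot\sigma$. The last statement of the theorem follows by letting $k$ tend to infinity.
\end{proof}

\subsection{Circle bundles and mapping tori}
It remains to find suitable covers. For graph manifolds we use the cohomology classes on tori which appear in \cite[Theorem 2.15]{Nag16}. There they are extended over the blocks of a finite cover, with finite coefficients. In an infinite cyclic cover they extend with integer coefficients. See \cite{KL24} for closely related structure results on $3$-manifold groups.

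\begin{lem}\label{Lem:Free}
The fundamental group of a closed aspherical $3$-manifold $N$ has a subgroup of finite index whose second derived subgroup is free.
\end{lem}
\begin{proof}
We may pass to finite covers. Recall that a non-compact surface has free fundamental group, so that the commutator subgroup of a surface group is free.

If $N$ fibres over the circle, then the commutator subgroup of $\pi_1(N)$ lies in a surface group. If $N$ is an oriented circle bundle over a surface, then it lies in the product of $\IZ$ and a free group. In both cases the second derived subgroup is free.

If $N$ is not a graph manifold, then it virtually fibres \cite{Ago08, Ago13, PW18}. By \cite[Lemmas 2.9 and 2.13]{Nag16} only the following case remains. The manifold $N$ is a union of blocks $\Sigma_B \times S^1$, where each $\Sigma_B$ has positive genus, and on each gluing torus the two Seifert fibres have non-zero intersection number.

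Choose a non-separating vertical torus in every block, and let $\widehat N$ be the infinite cyclic cover dual to the union of these tori. The gluing tori lift homeomorphically to $\widehat N$. Its blocks have the form $\widehat\Sigma_B \times S^1$, with $\widehat\Sigma_B$ connected and non-compact. Let $D > 0$ be a common multiple of the intersection numbers of the fibres. On each gluing torus there is an integral cohomology class which takes the value $D$ on both fibres. Represent it by a linear map to $S^1$.

As $\widehat \Sigma_B$ is non-compact, we have $H^2(\widehat\Sigma_B,\partial\widehat\Sigma_B;\IZ) = 0$. So the maps on the tori extend over each block to a map of the form $(y,z) \mapsto u(y)z^D$. Together these give a submersion $\widehat N \rightarrow S^1$. It has a transverse vector field which is tangent to the parallel tori in collars of the gluing tori, and tangent to the Seifert fibres elsewhere. This vector field is complete, so the submersion is a fibre bundle.

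Each component of the fibre contains a cover of some $\widehat\Sigma_B$, and so it is non-compact. Thus the kernel of $\pi_1(\widehat N) \rightarrow \IZ$ is free. It contains the second derived subgroup of $\pi_1(N)$.
\end{proof}

\begin{thm}\label{Thm:Examples}
Let $W$ be a closed oriented smooth $4$-manifold, and let $N$ be a closed aspherical $3$-manifold. Suppose that $W$ is homotopy equivalent to a circle bundle over $N$, or to the mapping torus of a diffeomorphism of $N$. Then every class $\sigma \in H_2(W;\IZ)$ satisfies
\begin{align*}
\Comp(\sigma) \geq |\sigma\cdot\sigma|.
\end{align*}
\end{thm}
\begin{proof}
Let $H \subset \pi_1(N)$ be a subgroup as in Lemma~\ref{Lem:Free}. After making it smaller, we may assume that it is characteristic.

In the first case, $\pi_1(W)$ has a subgroup $\pi$ of finite index which is a central extension of $H$ by $\IZ$. The second derived subgroup of $\pi$ lies in the product of $\IZ$ and a free group. In the second case, $\pi = H \rtimes \IZ$ has finite index in $\pi_1(W)$, and its commutator subgroup lies in $H$. Either way the third derived subgroup of $\pi$ is free.

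Replace $\pi$ by its normal core. Its third derived subgroup is then a free normal subgroup of $\pi_1(W)$, and the quotient is virtually solvable, hence amenable. Since $W$ is aspherical, the corresponding cover $\widehat W$ is homotopy equivalent to a graph. So $H_2(\widehat W;\IZ) = 0$, and Theorem~\ref{Thm:Amenable} applies.
\end{proof}

\begin{rem}\label{Rem:Limits}
\begin{enumerate}
\item Let $W$ be homotopy equivalent to a circle bundle over $N$, and let $p \colon W \rightarrow N$ be the resulting map. Gabai's theorem on singular surfaces \cite[Corollary 6.18]{Gab83} gives $\Comp(\sigma) \geq \|p_*\sigma\|_T$. Thus each of the two summands in \eqref{Eq:Known} is a lower bound for every smooth structure. We do not know whether their sum is.
\item The dependence on $k$ in Theorem~\ref{Thm:Amenable} has the correct order. The universal cover of $S^2 \times T^2$ satisfies the hypothesis for the class $\sigma = k[T^2] + k[S^2]$. Resolving $k$ tori and $k$ spheres gives a surface in this class with $\chi_- = (1 - 1/k)\,\sigma\cdot\sigma$.
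\item Amenability cannot be dropped. By the reflection group trick \cite{Dav83}, the disc bundle of Euler number one over the torus embeds in a closed aspherical $4$-manifold.
\end{enumerate}
\end{rem}

\end{document}
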